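\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimB}{\overline{\dim}_{\mathrm B}}
\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\Visdim}{Visdim}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Conformal dimension of hyperbolic groups:\\ Visual metrics and critical exponents}
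\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Kleiner's conjecture that the conformal dimension of the boundary of a hyperbolic group can be computed from the geometric actions of the group.
For a nonelementary hyperbolic group $G$, we show that the conformal dimension of $\partial G$ equals each of the following:
\begin{enumerate}[(1)]
\item the infimum of the Hausdorff dimensions of visual metrics, over all geometric actions of $G$;
\item the same infimum, over the Cayley graphs of $G$ only;
\item the infimum of a dynamical critical exponent, over all metrics that induce the topology of $\partial G$.
\end{enumerate}
The analogue of (1) for $\mathrm{CAT}(-1)$ actions is false. We give Coxeter groups of conformal dimension $1$ whose $\mathrm{CAT}(-1)$ actions all have critical exponent above any prescribed bound.

The proof adapts the dynamical critical exponent that He, Jiao and Xu introduced for groups of circle diffeomorphisms.
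The elements counted by this exponent are the generators of the required Cayley graphs.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and the main theorem}

The least dimension that a fractal can have after a controlled change of metric is an invariant with many uses.
Pansu \cite{Pan} introduced it to distinguish negatively curved homogeneous spaces.
It has since entered the rigidity theory of hyperbolic buildings \cite{Bou97}, the uniformization of boundaries of groups \cite{BK05}, the study of $\ell^p$-cohomology and of actions on Banach spaces \cite{BouK,Bou16}, the theory of splittings \cite{CM}, and analysis on self-similar spaces \cite{KL,Car,Kig}.
A general reference is \cite{MT}.

Boundaries of groups are the basic examples.
Throughout the paper, $G$ is a nonelementary word-hyperbolic group and $Z=\partial G$ is its Gromov boundary.
Suppose that $G$ acts \emph{geometrically} on $X$, meaning that $X$ is a proper geodesic space and the action is isometric, proper and cocompact.
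Then $X$ is hyperbolic and its boundary is identified with $Z$.
Fix $o\in X$.
A metric $d$ on $Z$ is \emph{visual with parameter $\alpha>0$} if
\[d(\xi,\eta)\asymp e^{-\alpha(\xi|\eta)_o},\]
where $(\cdot|\cdot)_o$ is the Gromov product.
The \emph{critical exponent} of the action is
\[h(X)=\limsup_{n\to\infty}\frac1n\log\#\{g\in G: d_X(o,go)\leqslant n\}.\]
Two metrics $d,d'$ on $Z$ are \emph{quasisymmetrically equivalent} if there is a homeomorphism $\omega$ of $[0,\infty)$ such that $d(\xi,\zeta)\leqslant t\,d(\xi,\eta)$ implies $d'(\xi,\zeta)\leqslant\omega(t)\,d'(\xi,\eta)$.
The classical facts about these notions are as follows; see \cite{GH,Coo,MT}.

\begin{theorem}[Gromov, Coornaert]\label{thm: classical}
Let $G$ act geometrically on $X$.
\begin{enumerate}[(1)]
\item Visual metrics exist for all sufficiently small parameters.
\item A visual metric with parameter $\alpha$ is Ahlfors regular of dimension $Q=h(X)/\alpha>0$. That is, some measure gives mass $\asymp r^Q$ to every ball of radius $r\leqslant\diam Z$.
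\item All visual metrics of all geometric actions of $G$ are quasisymmetrically equivalent.
\end{enumerate}
\end{theorem}

The \emph{conformal gauge} is the set of all metrics on $Z$ that are quasisymmetrically equivalent to a visual metric.
The \emph{(Ahlfors regular) conformal dimension} and the \emph{visual dimension} are
\begin{align*}
\Confdim Z&=\inf\{\dimH(Z,d): d\text{ is an Ahlfors regular metric in the conformal gauge}\},\\
\Visdim G&=\inf\{\dimH(Z,d): d\text{ is a visual metric of a geometric action of }G\}.
\end{align*}
The first is a quasi-isometry invariant by construction.
The second is also called the equivariant conformal dimension.
It is the quantity that occurs in arguments that need an isometric action, for instance in the work of Emerson--Nica on Fredholm modules \cite{EN} and of Hume--Mackay--Tessera on Poincar\'e profiles \cite{HMT}.
Theorem \ref{thm: classical} gives $\Confdim Z\leqslant\Visdim G$.
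The following conjecture is recorded in Kapovich's problem list \cite{Kap}, which grew out of a 2005 workshop.

\begin{conjecture}[Kleiner]\label{conj: Kleiner}
$\Confdim Z=\Visdim G$.
\end{conjecture}

Equality was known for families in which good actions can be written down.
These include virtually free groups, uniform lattices of rank one \cite{Pan}, uniform lattices of right-angled Fuchsian buildings \cite{Bou97}, and certain amalgams of surface groups \cite{Buy}.
For a general group, the conformal dimension has descriptions by combinatorial modulus, due to Keith--Kleiner and Carrasco Piaggio (see \cite{Car}), and by $\ell^p$-cohomology \cite{BouK}.
They do not provide an isometric action.
A metric in the gauge is visual for some hyperbolic space, but in general $G$ acts on that space only by quasi-isometries.
As far as we know, the conjecture was open.

We approach it through the dynamics of $G$ on $Z$.
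For a group of circle diffeomorphisms there is no hyperbolic plane in which to count orbit points.
He, Jiao and Xu \cite{HJX} count instead the elements that contract some interval of definite size by a factor no smaller than $e^{-n}$, and they relate the resulting exponent to the dimension of the minimal set.
We make the same count, with triples of points in place of derivatives.

Call a metric on $Z$ \emph{compatible} if it induces the topology of $Z$.
For a three-point set $T\subset Z$, let $\sep T$ be the least distance between two of its points.

\begin{definition}\label{def: DCE}
For a compatible metric $d$, put
\[A_n(\ve)=\{g\in G:\text{ there is a triple }T\text{ with }\sep T\geqslant\ve\text{ and }\sep(gT)\geqslant e^{-n}\}.\]
The \emph{dynamical critical exponent} of $G$ with respect to $d$ is
\[\delta(G,d)=\lim_{\ve\to0^+}\limsup_{n\to\infty}\frac1n\log\#A_n(\ve)\in[0,\infty].\]
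\end{definition}

Below, $\dimB$ is the upper box dimension.
Cayley graphs are taken with respect to finite generating sets and have edges of length one.

\begin{maintheorem}
Let $G$ be a nonelementary word-hyperbolic group with boundary $Z$.
\begin{enumerate}[(1)]
\item\label{main: box} Every metric $d$ in the conformal gauge satisfies $\delta(G,d)=\dimB(Z,d)$.
\item\label{main: Cayley} For every compatible metric $d$ and every $p>\delta(G,d)$, some Cayley graph of $G$ has a visual metric of Hausdorff dimension $p$.
\item\label{main: Kleiner} Conjecture \ref{conj: Kleiner} holds. More precisely,
\[\Confdim Z=\Visdim G=\inf\{\delta(G,d):d\text{ compatible}\},\]
and the infimum defining $\Visdim G$ may be restricted to Cayley graphs.
\item\label{main: Hausdorff} Every metric $d$ in the conformal gauge, Ahlfors regular or not, satisfies $\dimH(Z,d)\geqslant\Visdim G$.
\end{enumerate}
\end{maintheorem}

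In particular, the visual dimension is a quasi-isometry invariant, and it may be replaced by the conformal dimension wherever it is used.
The Cayley graphs in \eqref{main: Cayley} are explicit: their generating sets are $A_n(\ve)\cup A_n(\ve)^{-1}$.
If $d$ is an Ahlfors $Q$-regular metric in the gauge, they have visual metrics of dimension at most $Q+O(1/n)$.

\subsection{Around the main theorem}

Three points help to locate the scope of the theorem.

\paragraph{M\"obius actions and $\mathrm{CAT}(-1)$ spaces.}
A compatible metric $d$ is \emph{M\"obius} if $G$ preserves the cross-ratios
\[\frac{d(\xi_1,\xi_2)\,d(\xi_3,\xi_4)}{d(\xi_1,\xi_3)\,d(\xi_2,\xi_4)}.\]
Mineyev \cite{Min} proved that such metrics exist and used them to define a hyperbolic dimension; see also Nica \cite{Nic}.
For a geometric action on a $\mathrm{CAT}(-1)$ space, $e^{-(\cdot|\cdot)_o}$ is a M\"obius metric \cite{Bou95}.
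The cross-ratios of any visual metric are preserved up to a bounded factor, so one might expect the Main Theorem to hold with M\"obius metrics.
It does not.

\begin{theorem}\label{thm: Mobius gap}
There are an absolute constant $c>0$ and hyperbolic right-angled Coxeter groups $W_k$, $k\geqslant9$, with $\Confdim\partial W_k=1$, such that:
\begin{enumerate}[(1)]
\item every M\"obius metric on $\partial W_k$ has Hausdorff dimension at least $c\log k$;
\item every geometric action of $W_k$ on a $\mathrm{CAT}(-1)$ space has critical exponent at least $c\log k$.
\end{enumerate}
\end{theorem}

These groups do act geometrically on $\mathrm{CAT}(-1)$ spaces, by Moussong's theorem \cite[Chapter 12]{Dav}.

\paragraph{Regularity of the metric.}
Part \eqref{main: Cayley} assumes neither quasisymmetry nor a doubling condition.
The last expression in \eqref{main: Kleiner} therefore computes the conformal dimension directly from the topological action of $G$ on $Z$.
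Part \eqref{main: Hausdorff} implies that Ahlfors regularity can be dropped from the definition of $\Confdim Z$.
This consequence is due to Eriksson-Bique \cite{EB}, who proved it for connected and locally connected quasiself-similar spaces.

\paragraph{Attainment.}
The list \cite{Kap} also proposes a bolder statement: if the conformal dimension is attained, then a visual metric attains it.
We do not prove this.
Our construction loses a constant factor at one scale, so it only approaches the infimum.

\subsection{An application: harmonic measures of almost minimal dimension}

The simple random walk on a Cayley graph of $G$ converges almost surely to a point of $Z$.
The law of that point is the \emph{harmonic measure}, the unique stationary probability measure of the walk on $Z$.
Our generating sets make it comparable to the Hausdorff measure of an almost optimal metric.

\begin{corollary}\label{cor: walk}
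For every $p>\Confdim Z$ there are a Cayley graph of $G$ and a metric $\theta$ in the conformal gauge such that the harmonic measure $\nu$ of the simple random walk satisfies
\[\nu(B_\theta(\xi,r))\asymp r^p\qquad\text{for all }\xi\in Z,\ 0<r\leqslant\diam_\theta Z.\]
\end{corollary}

By the definition of the conformal dimension, no $p<\Confdim Z$ has this property.

\subsection{Main ingredients}

\paragraph{Dynamical critical exponents.}
A metric in the gauge defines no invariant distance on $G$, but its dynamical critical exponent still makes sense.
As in \cite{HJX}, we match small balls with the group elements that expand them to a definite size.
This identifies the exponent with a dimension.
In our setting the expanding elements come from geodesic rays.

\paragraph{Variational principle.}
He, Jiao and Xu take the elements counted at one large scale and turn them into the generators of a free semigroup.
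Iteration gives a uniformly hyperbolic system, whose dimension is close to the logarithm of the number of generators divided by the scale.
We use the same passage from one scale to an iterated system, in the opposite direction.
They need a lower bound on growth, hence freeness.
We need an upper bound, so relations among the generators do no harm, and we let $A_n(\ve)$ generate the whole group.
Adding the inverses at most doubles the number of generators.

\paragraph{From one scale to all scales.}
It remains to show that the new Cayley graph admits a visual parameter close to $n$.
The usual construction allows a parameter of the order of the reciprocal of the hyperbolicity constant, and this is not enough (Remark \ref{rem: classical range}).
Proposition \ref{prop: criterion} gives a criterion that is checked at a single scale.
It asks only for \emph{upper} bounds on the lengths of finitely many elements.
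For this reason, the shortcuts created by inverses and relations cannot spoil it.

The idea of iterating weights that are admissible at one scale is central to \cite{KL,Car,Kig,EB}.
The induction on chains goes back to Frink's metrization lemma, which Gerasimov \cite{Ger} used equivariantly to construct Floyd maps.

\subsection*{Organization.}
Section \ref{sec: prelim} collects facts about hyperbolic length functions.
Section \ref{sec: DCE} compares the dynamical critical exponent with the box dimension.
Visual metrics are constructed in Section \ref{sec: visual}, and the obstruction for M\"obius metrics is developed in Section \ref{sec: Mobius}.
Section \ref{sec: proofs} deduces the results stated above.

\subsection*{Notation and conventions.}
The identity of $G$ is $1$, and $\#F$ is the cardinality of a finite set $F$.
The relation $a\ll b$ means $a\leqslant Cb$, and $a\asymp b$ means $a\ll b\ll a$.
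Unless stated otherwise, these constants and those in $O(1)$ may depend on the metrics and length functions under discussion.
They never depend on points of $Z$ or on elements of $G$.
Further dependence is shown by a subscript.

\section{Preliminaries}\label{sec: prelim}

\subsection{Hyperbolic length functions}

A \emph{length function} is a map $\ell:G\to[0,\infty)$ with $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\leqslant\ell(g)+\ell(h)$.
Let $\cL(G)$ be the set of length functions for which the pseudometric $\ell(x^{-1}y)$ is Gromov hyperbolic and is quasi-isometric to a word metric through the identity map.
This set is closed under multiplication by positive constants.
It contains $g\mapsto d_X(o,go)$ for every geometric action.

Let $\ell\in\cL(G)$.
The Gromov product $(x|y)=\frac12(\ell(x)+\ell(y)-\ell(x^{-1}y))$ extends to $G\cup Z$, and it is finite on pairs of distinct points.
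We use the following standard properties; see \cite[Chapter 7]{GH}, and \cite[Section 2 and Appendix A]{BHM} for metrics that are not geodesic.
\begin{enumerate}[(H1)]
\item For $x,y,z\in G\cup Z$ and $g\in G$,
\[(x|z)\geqslant\min\{(x|y),(y|z)\}-O(1),\qquad 0\leqslant(g|x)\leqslant\ell(g).\]
\item For distinct $x,y\in G\cup Z$ and $g\in G$,
\[(g^{-1}x|g^{-1}y)=(x|y)+\ell(g)-(g|x)-(g|y)+O(1).\]
For $x,y\in G$ this is an exact identity.
\item Let $d$ be a compatible metric. On any set of pairs of points of $Z$, the distance $d$ is bounded away from zero if and only if the Gromov product is bounded above.
\item If $(g_j)$ is a geodesic ray from $1$ to $\xi\in Z$ in a fixed Cayley graph, then $(g_j|\xi)=\ell(g_j)+O(1)$.
\end{enumerate}
A \emph{visual metric of $\ell$ with parameter $\alpha$} is a metric comparable to $e^{-\alpha(\cdot|\cdot)}$.
Theorem \ref{thm: classical} holds for all $\ell\in\cL(G)$ \cite{BHM}.
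In particular, these metrics belong to the conformal gauge.

\begin{lemma}\label{lem: expanding}
For distinct $\xi,\eta\in Z$ there is $m=m_\ell(\xi,\eta)\in G$ such that each of $\ell(m)$, $(m|\xi)$ and $(m|\eta)$ equals $(\xi|\eta)+O(1)$.
Moreover, $(m^{-1}\xi|m^{-1}\eta)=O(1)$.
\end{lemma}

\begin{proof}
Along the ray in (H4), $\ell(g_j)$ starts at $0$, has bounded increments and tends to infinity.
So some $m=g_j$ has $\ell(m)=(\xi|\eta)+O(1)$.
The estimate for $(m|\xi)$ is (H4), and the one for $(m|\eta)$ then follows from (H1).
The last assertion follows from (H2).
\end{proof}

We fix such a choice for every pair and call it the \emph{expanding element} of the pair.

\subsection{Random walks}

This subsection is needed only for Corollary \ref{cor: walk}.
Let $\mu$ be a symmetric probability measure on $G$ whose support is finite and generates $G$.
Let $F(g)$ be the probability that the $\mu$-random walk started at $1$ ever visits $g$.
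The \emph{Green length} is $\ell_\mu(g)=-\log F(g)$.

\begin{theorem}[{Blach\`ere--Ha\"issinsky--Mathieu \cite[Theorem 1.1 and Corollary 1.2]{BHM}}]\label{thm: Green}
The function $\ell_\mu$ belongs to $\cL(G)$.
For a visual metric of $\ell_\mu$ with parameter $\alpha$, the harmonic measure is Ahlfors regular of dimension $1/\alpha$.
\end{theorem}

There is no need for $\alpha$ to be small here, because any two visual metrics of $\ell_\mu$ are comparable to powers of each other.

\section{Dynamical critical exponents}\label{sec: DCE}

In this section $d$ is a compatible metric.
We fix a word length $|\cdot|$ on $G$.
All Gromov products, and the expanding elements $m(\xi,\eta)$, refer to this word length.

\subsection{Counting expanding elements}

Put
\[M_n=\{m(\xi,\eta):d(\xi,\eta)\geqslant e^{-n}\}.\]
This set is finite, by (H3) and Lemma \ref{lem: expanding}.
It differs little from the sets in Definition \ref{def: DCE}.

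\begin{lemma}\label{lem: A and M}
\begin{enumerate}[(1)]
\item There is $\ve_0>0$ with the following two properties. For all distinct $\xi,\eta\in Z$, the element $m=m(\xi,\eta)$ satisfies $d(m^{-1}\xi,m^{-1}\eta)\geqslant\ve_0$. For all large $n$, we have $M_n\subset A_n(\ve_0)$.
\item For every $\ve>0$ there is a finite set $F_\ve\subset G$ such that $A_n(\ve)\subset M_nF_\ve$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix a triple $T_0$ and write $\sep T_0=2c_0$.
A point of $Z$ is at distance less than $c_0$ from at most one point of $T_0$.
So, given $\xi\ne\eta$, some $\zeta\in T_0$ is at distance at least $c_0$ from both.
By (H3), the products $(\xi|\zeta)$ and $(\eta|\zeta)$ are bounded.
By (H2) and Lemma \ref{lem: expanding},
\[(m^{-1}\xi|m^{-1}\zeta)\leqslant(\xi|\zeta)+|m|-(m|\xi)+O(1)=O(1).\]
The same holds for $(m^{-1}\eta|m^{-1}\zeta)$, and $(m^{-1}\xi|m^{-1}\eta)$ is bounded too.
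By (H3), the triple $T=m^{-1}\{\xi,\eta,\zeta\}$ has $\sep T\geqslant\ve_0$ for a constant $\ve_0>0$.
If $d(\xi,\eta)\geqslant e^{-n}$ and $e^{-n}\leqslant c_0$, then $\sep(mT)\geqslant e^{-n}$, so $m\in A_n(\ve_0)$.

(2) Let $g\in A_n(\ve)$, with triple $T$.
The Gromov products of distinct points of $T$ are $O_\ve(1)$.
By (H1), there are therefore two points $x,y\in T$ for which $(g^{-1}|x)$ and $(g^{-1}|y)$ are $O_\ve(1)$.
Put $\xi=gx$, $\eta=gy$ and $m=m(\xi,\eta)$, so that $m\in M_n$.
Apply (H2), with $g^{-1}$ in place of $g$, to the pairs $(x,y)$ and $(1,x)$.
This gives
\[(\xi|\eta)=|g|+O_\ve(1),\qquad(g|\xi)=|g|+O_\ve(1).\]
Hence $|m|$ and $(m|\xi)$ also equal $|g|+O_\ve(1)$, and (H1) gives $(m|g)\geqslant|g|-O_\ve(1)$.
Thus $|m^{-1}g|=|m|+|g|-2(m|g)$ is bounded in terms of $\ve$.
\end{proof}

From now on, $\ve_0=\ve_0(d)$ is the constant of this lemma.
The sets $A_n(\ve)$ grow as $\ve$ decreases, so the lemma shows that the limit in Definition \ref{def: DCE} is already reached at $\ve_0$.

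\begin{corollary}\label{cor: fixed epsilon}
The sets $A_n(\ve)$ are finite, and $\#A_n(\ve_0)\asymp\#M_n$ for large $n$. Moreover,
\[\delta(G,d)=\limsup_{n\to\infty}\frac1n\log\#A_n(\ve_0).\]
\end{corollary}

\subsection{Comparison with the box dimension}

Quasisymmetry enters our arguments only through the next lemma.
It says that, up to a bounded error, one element expands all well-separated pairs in a ball.

\begin{lemma}\label{lem: gauge}
Let $d$ belong to the conformal gauge.
There is a finite set $F\subset G$ with the following property.
Let $r>0$ and let $E\subset Z$ have diameter at most $8r$.
If $\xi,\eta,\xi',\eta'\in E$ satisfy $d(\xi,\eta)\geqslant r$ and $d(\xi',\eta')\geqslant r$, then
\[m(\xi,\eta)^{-1}m(\xi',\eta')\in F.\]
\end{lemma}

\begin{proof}
Every $\zeta\in E$ satisfies $d(\xi,\zeta)\leqslant8\,d(\xi,\eta)$.
Since $d$ is quasisymmetrically equivalent to a visual metric of $|\cdot|$, it follows that
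\[(\xi|\zeta)\geqslant(\xi|\eta)-O(1).\]
Taking $\zeta=\xi'$ and $\zeta=\eta'$ and using (H1), we get $(\xi'|\eta')\geqslant(\xi|\eta)-O(1)$.
By symmetry, $(\xi'|\eta')=(\xi|\eta)+O(1)$.
So the two expanding elements $m,m'$ both have length $(\xi|\eta)+O(1)$.
Also,
\[(m|m')\geqslant\min\{(m|\xi),(\xi|\xi'),(\xi'|m')\}-O(1)\geqslant(\xi|\eta)-O(1).\]
Therefore $|m^{-1}m'|$ is bounded independently of $r$ and $E$.
\end{proof}

Let $N_n$ be the largest cardinality of a subset of $Z$ whose points are at mutual distance at least $e^{-n}$.
Then $\dimB(Z,d)=\limsup_n\frac1n\log N_n$.

\begin{proposition}\label{prop: box}
Every compatible metric satisfies $\delta(G,d)\geqslant\dimB(Z,d)$.
Equality holds if $d$ belongs to the conformal gauge.
If, in addition, $d$ is Ahlfors $Q$-regular, then $\#A_n(\ve_0)\ll e^{Qn}$.
\end{proposition}

\begin{proof}
Let $E_n$ be a set realizing $N_n$, where $n$ is large enough that $N_n\geqslant2$.
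For $\xi\in E_n$, choose $\eta_\xi\in E_n\setminus\{\xi\}$ with $(\xi|\eta_\xi)$ maximal.
Consider the map $E_n\to M_n$ that sends $\xi$ to $m(\xi,\eta_\xi)$.
Suppose that $\xi\ne\xi'$ have the same image $m$.
Both $(m|\xi)$ and $(m|\xi')$ equal $|m|+O(1)$, and $(\xi|\xi')\leqslant(\xi|\eta_\xi)=|m|+O(1)$.
So (H2) gives $(m^{-1}\xi|m^{-1}\xi')=O(1)$.
By (H3), $m^{-1}$ maps the fibre over $m$ to a uniformly separated subset of the compact space $Z$.
The fibres thus have bounded size, and $N_n\ll\#M_n$.
Corollary \ref{cor: fixed epsilon} gives the first assertion.

Now let $d$ belong to the gauge, and fix an integer $j_0$ with $e^{-j_0}>\diam Z$.
A pair with $d(\xi,\eta)\geqslant e^{-n}$ satisfies $e^{-j}\leqslant d(\xi,\eta)<e^{1-j}$ for some $j_0\leqslant j\leqslant n$.
Since $E_j$ is maximal, $\xi$ is within $e^{-j}$ of some $x\in E_j$, and both $\xi$ and $\eta$ lie in $B(x,4e^{-j})$.
By Lemma \ref{lem: gauge} with $r=e^{-j}$, the pairs with the same $j$ and $x$ have at most $\#F$ expanding elements between them.
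Hence
\[\#M_n\ll\sum_{j=j_0}^nN_j.\]
The right-hand side is $\ll nN_n$, which proves the equality.
In the $Q$-regular case we have $N_j\ll e^{Qj}$, and the sum is $\ll e^{Qn}$.
\end{proof}

\section{Visual metrics}\label{sec: visual}

\subsection{A criterion at one scale}

Fix a compatible metric $d$, a number $0<\ve\leqslant\ve_0$ and a length function $\ell\in\cL(G)$.
In this subsection, Gromov products refer to $\ell$.
We measure a pair of points by the cost of pulling them a distance $\ve$ apart.
Put $q(\xi,\xi)=0$ and, for $\xi\ne\eta$,
\begin{equation}\label{eqn: q}
q(\xi,\eta)=\max\{e^{-\ell(g)}:g\in G,\ d(g^{-1}\xi,g^{-1}\eta)\geqslant\ve\}.
\end{equation}
The set is nonempty by Lemma \ref{lem: A and M}, and the maximum exists because $\ell$ has finite balls.
The function $q$ is symmetric and at most $1$.
If $h$ realizes $q(\xi,\eta)$, then $gh$ is admissible for the pair $(g\xi,g\eta)$.
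Hence
\begin{equation}\label{eqn: transfer}
q(g\xi,g\eta)\geqslant e^{-\ell(g)}q(\xi,\eta)\qquad\text{for all }g\in G.
\end{equation}
There is no multiplicative error in \eqref{eqn: transfer}, which allows us to iterate it.

\begin{lemma}\label{lem: q visual}
We have $q(\xi,\eta)\asymp e^{-(\xi|\eta)}$.
\end{lemma}

\begin{proof}
Let $g$ be admissible in \eqref{eqn: q}.
By (H3), $(g^{-1}\xi|g^{-1}\eta)$ is bounded.
By (H2) and (H1), it is at least $(\xi|\eta)-\ell(g)-O(1)$.
So $\ell(g)\geqslant(\xi|\eta)-O(1)$, which is the upper bound for $q$.

For the lower bound, let $m=m_\ell(\xi,\eta)$.
By Lemma \ref{lem: expanding} and (H3), we have $d(m^{-1}\xi,m^{-1}\eta)\geqslant e^{-n_1}$ for some $n_1$ independent of the pair.
By Lemma \ref{lem: A and M}, some $h$ in the finite set $M_{n_1}$ satisfies $d(h^{-1}m^{-1}\xi,h^{-1}m^{-1}\eta)\geqslant\ve_0$.
Then $mh$ is admissible, and $\ell(mh)\leqslant(\xi|\eta)+O(1)$.
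\end{proof}

\begin{proposition}\label{prop: criterion}
Suppose that there is a function $r:Z\to(0,\ve/4]$, bounded away from zero, such that
\begin{equation}\label{eqn: criterion}
r(\xi)\leqslant d(\xi,\eta)\leqslant2r(\xi)\quad\Longrightarrow\quad q(\xi,\eta)\geqslant\frac{4r(\xi)}{\ve}.
\end{equation}
Then $\ell$ has a visual metric with parameter $1$.
\end{proposition}

\begin{proof}
Put $r_*=\inf r$ and
\[c=\inf\{q(\xi,\eta):d(\xi,\eta)\geqslant r_*\}.\]
By Lemma \ref{lem: q visual} and (H3), we have $0<c\leqslant1$.
For a chain $\gamma=(\xi_0,\dots,\xi_k)$ of points of $Z$, let $L(\gamma)=\sum_{i=1}^kq(\xi_{i-1},\xi_i)$.
We prove by induction on $k$ that
\begin{equation}\label{eqn: chain}
L(\gamma)\geqslant c\,q(\xi_0,\xi_k).
\end{equation}
This is clear if $k=1$ or $\xi_0=\xi_k$.
Let $k\geqslant2$ and $\xi_0\ne\xi_k$, and assume \eqref{eqn: chain} for all chains with fewer than $k$ steps.

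\medskip
\noindent\textbf{Step 1:} We reduce to chains whose endpoints are far apart.

Let $g$ realize $q(\xi_0,\xi_k)$.
By \eqref{eqn: transfer},
\[L(\gamma)\geqslant e^{-\ell(g)}L(g^{-1}\gamma)=q(\xi_0,\xi_k)\,L(g^{-1}\gamma).\]
The endpoints of $g^{-1}\gamma$ are at distance at least $\ve$.
So it suffices to prove $L(\gamma)\geqslant c$ for chains with $k$ steps and $d(\xi_0,\xi_k)\geqslant\ve$.
If some step has $d(\xi_{i-1},\xi_i)\geqslant r_*$, this holds by the definition of $c$.
We may therefore assume that all steps are shorter than $r_*$.

\medskip
\noindent\textbf{Step 2:} We cut the chain at the scale $r$.

Put $i_0=0$.
Given $i_j$, write $r_j=r(\xi_{i_j})$, and let $i_{j+1}$ be the least $i>i_j$ with $d(\xi_{i_j},\xi_i)\geqslant r_j$.
Stop at the first $j=J$ for which there is no such $i$.
Since all steps are shorter than $r_*$,
\begin{equation}\label{eqn: pieces}
r_j\leqslant d(\xi_{i_j},\xi_{i_{j+1}})\leqslant2r_j\qquad(0\leqslant j<J).
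\end{equation}
Also $d(\xi_{i_J},\xi_k)<r_J\leqslant\ve/4$.
The triangle inequality for $d$ gives $\ve\leqslant2\sum_{j<J}r_j+\ve/4$, and so
\begin{equation}\label{eqn: sum r}
\sum_{j<J}r_j\geqslant\frac\ve4.
\end{equation}

\medskip
\noindent\textbf{Step 3:} We apply the induction hypothesis to the pieces.

Let $\gamma_j$ be the part of $\gamma$ from index $i_j$ to index $i_{j+1}$.
Its endpoints are at distance at most $2r_j\leqslant\ve/2$.
So it is not the whole chain, and it has fewer than $k$ steps.
By the induction hypothesis, \eqref{eqn: pieces}, \eqref{eqn: criterion} and \eqref{eqn: sum r},
\[L(\gamma)\geqslant\sum_{j<J}L(\gamma_j)\geqslant c\sum_{j<J}q(\xi_{i_j},\xi_{i_{j+1}})\geqslant c\sum_{j<J}\frac{4r_j}{\ve}\geqslant c.\]
This proves \eqref{eqn: chain}.

\medskip
\noindent\textbf{Conclusion:}
Let $\theta(\xi,\eta)$ be the infimum of $L(\gamma)$ over all chains from $\xi$ to $\eta$.
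It is symmetric and satisfies the triangle inequality.
By \eqref{eqn: chain}, we have $cq\leqslant\theta\leqslant q$.
Lemma \ref{lem: q visual} shows that $\theta$ is a visual metric with parameter $1$.
\end{proof}

\subsection{Cayley graphs: a variational principle for critical exponents}

For a compatible metric $d$, put
\[S_n=\bigl(A_n(\ve_0)\cup A_n(\ve_0)^{-1}\bigr)\setminus\{1\},\qquad b=\log\frac4{\ve_0}.\]
The constant $b$ does not depend on $n$.

\begin{proposition}\label{prop: variational}
For all sufficiently large $n$, the finite set $S_n$ generates $G$ and the following hold.
\begin{enumerate}[(1)]
\item Every $\ell\in\cL(G)$ that is at most $n-b$ on $S_n$ has a visual metric with parameter $1$.
\item The Cayley graph of $(G,S_n)$ has a visual metric with parameter $n-b$. Its Hausdorff dimension is at most
\[p_n=\frac{\log(2\,\#A_n(\ve_0))}{n-b}.\]
\end{enumerate}
Moreover, $\limsup_{n\to\infty}p_n=\delta(G,d)$.
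\end{proposition}

\begin{proof}
The sets $A_n(\ve_0)$ increase with $n$.
Their union is $G$, because some triple has $\sep T\geqslant\ve_0$.
So $S_n$ generates $G$ for large $n$.
We also take $n$ so large that $n>b$ and $M_n\subset A_n(\ve_0)$.

(1) Use Proposition \ref{prop: criterion} with $\ve=\ve_0$ and the constant function $r=e^{-n}<\ve_0/4$.
If $d(\xi,\eta)\geqslant e^{-n}$, then by Lemma \ref{lem: A and M} the element $m(\xi,\eta)\in S_n\cup\{1\}$ is admissible in \eqref{eqn: q}.
Hence
\[q(\xi,\eta)\geqslant e^{-(n-b)}=\frac{4r}{\ve_0},\]
which is \eqref{eqn: criterion}.

(2) Apply (1) to $n-b$ times the word length of $S_n$.
This gives a visual metric with parameter $n-b$ for the Cayley graph.
The critical exponent of this graph is at most $\log\#S_n\leqslant\log(2\,\#A_n(\ve_0))$.
The bound on the dimension follows from Theorem \ref{thm: classical}.

The last assertion follows from Corollary \ref{cor: fixed epsilon}.
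\end{proof}

\subsection{Covers by balls of different sizes}

The Hausdorff dimension is defined by covers that involve many scales at once.
To use such a cover, we give the generators different lengths.

\begin{proposition}\label{prop: weighted}
Let $d$ belong to the conformal gauge, and let $p>\dimH(Z,d)$.
Then $G$ acts geometrically on a metric graph that has a visual metric of Hausdorff dimension at most $p$.
\end{proposition}

\begin{proof}
Let $F$ be the finite set of Lemma \ref{lem: gauge}.
By compactness, there is $0<\ve\leqslant\ve_0$ such that each element of $F$ maps pairs at distance at least $\ve_0$ to pairs at distance at least $\ve$.
We claim that for every $x\in Z$ and $r>0$ there is $g\in G$ such that
\begin{equation}\label{eqn: ball expander}
\xi,\eta\in B(x,3r),\quad d(\xi,\eta)\geqslant r\quad\Longrightarrow\quad d(g^{-1}\xi,g^{-1}\eta)\geqslant\ve.
\end{equation}
If there is no such pair, take $g=1$.
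Otherwise let $g$ be the expanding element of one such pair.
For any other such pair, with expanding element $m$, we have $g^{-1}=(g^{-1}m)\,m^{-1}$ and $g^{-1}m\in F$.
So Lemma \ref{lem: A and M} gives \eqref{eqn: ball expander}.

The space $Z$ is compact and has zero $p$-dimensional Hausdorff measure.
It therefore has a finite cover by open balls $B(x_i,r_i)$ with
\[\sum_i\Bigl(\frac{4r_i}{\ve}\Bigr)^p\leqslant\frac18.\]
In particular, $r_i<\ve/4$.
Let $g_i$ satisfy \eqref{eqn: ball expander} for $(x_i,r_i)$, and put $\lambda_i=\log(\ve/(4r_i))>0$.
Extend the list of pairs $(g_i,\lambda_i)$ by the elements of a finite generating set of $G$, with lengths so large that the extended list satisfies
\[2\sum_ie^{-p\lambda_i}\leqslant\frac12.\]
Let $X$ be the graph with vertex set $G$ and an edge of length $\lambda_i$ from $g$ to $gg_i$, for every $g$ and every $i$.
Loops and multiple edges are allowed.
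The group $G$ acts geometrically on $X$.
Put $\ell(g)=d_X(1,g)$.
Summing over all edge paths from $1$, we get
\[\sum_{g\in G}e^{-p\ell(g)}\leqslant\sum_{k\geqslant0}\Bigl(2\sum_ie^{-p\lambda_i}\Bigr)^k\leqslant2.\]
Hence $h(X)\leqslant p$.

For $\xi\in Z$, choose a ball $B(x_i,r_i)$ of the cover containing $\xi$, and put $r(\xi)=r_i$.
If $r_i\leqslant d(\xi,\eta)\leqslant2r_i$, then \eqref{eqn: ball expander} gives
\[q(\xi,\eta)\geqslant e^{-\ell(g_i)}\geqslant e^{-\lambda_i}=\frac{4r(\xi)}\ve.\]
By Proposition \ref{prop: criterion}, $X$ has a visual metric with parameter $1$.
Its dimension is $h(X)\leqslant p$.
\end{proof}

\section{M\"obius metrics}\label{sec: Mobius}

The constant $c$ in the proof of Proposition \ref{prop: criterion} may be very small, and this does not affect the dimension.
A M\"obius metric leaves no such freedom, because it yields an action on a space with a universal hyperbolicity constant.
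We show this first, and then exhibit groups for which all such actions have fast growth.

A metric space is \emph{$\Delta$-hyperbolic} if $(x|z)_o\geqslant\min\{(x|y)_o,(y|z)_o\}-\Delta$ for all $x,y,z,o$.
Equivalently, the mutual distances of any four points satisfy
\[D_{12}+D_{34}\leqslant\max\{D_{13}+D_{24},\,D_{14}+D_{23}\}+2\Delta.\]

\subsection{The hyperbolic space of a M\"obius metric}

The following construction is a version of the injective hull \cite{Lang}.
It is essentially the M\"obius space of Biswas \cite{Bis}.
We give the proof because we need the uniform constant.

\begin{lemma}\label{lem: hull}
Let $d$ be a M\"obius metric on $Z$.
Then $G$ acts isometrically on a geodesic $(\log4)$-hyperbolic space $X$ with the following property.
For each $f\in X$ there is $c_f>0$ such that
\begin{equation}\label{eqn: lower Lipschitz}
d(g\xi,g\eta)\geqslant c_f\,e^{-d_X(f,gf)}\,d(\xi,\eta)\qquad\text{for all }g\in G,\ \xi,\eta\in Z.
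\end{equation}
\end{lemma}

\begin{proof}
For $g\in G$, write $R(\xi,\eta)=d(g\xi,g\eta)/d(\xi,\eta)$.
For distinct $\xi,\eta,\zeta$, put
\[|g'|(\xi)=\frac{R(\xi,\eta)R(\xi,\zeta)}{R(\eta,\zeta)}.\]
Since cross-ratios are preserved, this does not depend on $\eta$ or $\zeta$.
So $|g'|$ is a positive continuous function.
It obeys the chain rule, and $R(\xi,\eta)^2=|g'|(\xi)\,|g'|(\eta)$.

Let $\kappa=2\log d$, with value $-\infty$ on the diagonal.
Let $\cF$ be the nonempty convex set of bounded functions $f:Z\to\RR$ such that $f(\xi)+f(\eta)\geqslant\kappa(\xi,\eta)$ for all $\xi,\eta$.
Every point of $Z$ is at distance at least $\frac12\diam Z$ from some other point.
So the members of $\cF$ below a given $f$ have a common lower bound, and by Zorn's lemma one of them is minimal.
Let $X$ be the set of minimal members of $\cF$, with the supremum distance.
A bounded function $f$ belongs to $X$ exactly when
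\[f(\xi)=\sup_\eta\bigl(\kappa(\xi,\eta)-f(\eta)\bigr)\qquad\text{for all }\xi.\]
This condition is closed under uniform limits, so $X$ is complete.
It also shows that, for $f_1,f_2\in X$,
\begin{equation}\label{eqn: hull distance}
\sup(f_1-f_2)=\sup_{\xi,\eta}\bigl(\kappa(\xi,\eta)-f_1(\xi)-f_2(\eta)\bigr)=d_X(f_1,f_2).
\end{equation}
The second equality holds because the middle term is symmetric in $f_1$ and $f_2$.
By \eqref{eqn: hull distance}, any $f\in X$ below $\frac12(f_1+f_2)$ is a midpoint of $f_1$ and $f_2$.
Thus $X$ is geodesic.

The mutual distances of any four points of $Z$ satisfy
\[d_{12}d_{34}\leqslant4\max\{d_{13}d_{24},\,d_{14}d_{23}\}.\]
Indeed, we may assume that $d_{13}$ is the least of the four distances on the right, and then $d_{12}\leqslant2d_{23}$ and $d_{34}\leqslant2d_{14}$.
Take twice the logarithm and subtract $\sum_if_i(\xi_i)$.
By \eqref{eqn: hull distance}, the result is the four-point inequality for $X$ with $\Delta=\log4$.

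Finally, the formula $g^{-1}f=f\circ g-\log|g'|$ defines an isometric, order-preserving action of $G$ on $\cF$, and hence an action on $X$.
It gives $\log|g'|\geqslant-2\sup|f|-d_X(f,gf)$.
This is \eqref{eqn: lower Lipschitz} with $c_f=e^{-2\sup|f|}$.
\end{proof}

\subsection{Coxeter groups with many short generators}

For $k\geqslant9$, let $W_k$ be the right-angled Coxeter group with standard generators $s_i$ and $t_{ij}=t_{ji}$, where $1\leqslant i,j\leqslant k$ and $i\ne j$, and with relations
\[s_i^2=t_{ij}^2=1,\qquad s_it_{ij}=t_{ij}s_i.\]
Its defining graph is the complete graph on $k$ vertices with every edge subdivided once.
This graph has no cycle of length four, so $W_k$ is hyperbolic \cite[Chapter 12]{Dav}.
Any set of standard generators generates the Coxeter group of the induced subgraph, and this subgroup is isometrically embedded for the word metrics \cite[Chapter 4]{Dav}.

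We compute the conformal dimension from the following result.

\begin{theorem}[{Carrasco--Mackay \cite[Theorem 1.1]{CM}}]\label{thm: CM}
Let $G$ be a hyperbolic group that is not virtually free.
Suppose that $G$ is the fundamental group of a finite graph of groups whose edge groups are finite or two-ended.
Then $\Confdim\partial G$ is the maximum of $1$ and the conformal dimensions of the boundaries of the infinite vertex groups.
\end{theorem}

\begin{corollary}\label{cor: confdim one}
$\Confdim\partial W_k=1$.
\end{corollary}

\begin{proof}
Let $D_{ij}$ be the infinite dihedral group $\langle s_i,s_j\rangle$.
The group $W_k$ is obtained from $\langle s_1,\dots,s_k\rangle$ by amalgamating $D_{ij}\times\langle t_{ij}\rangle$ along $D_{ij}$, for all $i<j$.
The vertex groups are virtually free, so their boundaries have conformal dimension $0$.
The group $W_k$ is not virtually free, because it contains the reflection group of a right-angled hexagon.
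\end{proof}

\begin{lemma}\label{lem: Helly}
There is an absolute constant $C_0$ with the following property.
Let $W_k$ act isometrically on a geodesic $\Delta$-hyperbolic space $X$, where $\Delta>0$.
Then there are $x\in X$ and standard generators $u_1,\dots,u_N$, with $N\geqslant k/3$, such that no two of them commute and each moves $x$ by at most $C_0\Delta$.
\end{lemma}

\begin{proof}
Rescale so that $\Delta=1$.
In this proof the constants in $O(1)$ are absolute; in particular they do not depend on $k$.
We say that an isometry \emph{almost fixes} a point if it moves it by $O(1)$.
We use three standard facts \cite[Chapters III.H and III.$\Gamma$]{BH}.
\begin{enumerate}[(a)]
\item A finite group of isometries has an orbit of diameter $O(1)$.
\item Each side of a geodesic quadrilateral lies within $O(1)$ of the union of the other three. Also, $d_X(o,[u,v])=(u|v)_o+O(1)$ for every geodesic $[u,v]$.
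\item An isometry that almost fixes $u$ and $v$ almost fixes every point of $[u,v]$.
\end{enumerate}

For each ordered pair $i\ne j$, use (a) to choose a point $p_{ij}$ that is almost fixed by the finite group $\langle s_i,t_{ij}\rangle$.
Choose geodesics between these points, and put
\[U_i=\bigcup_{j,j'\ne i}[p_{ij},p_{ij'}]\ \cup\ \bigcup_{j\ne i}[p_{ij},p_{ji}].\]
By (c), each point of $U_i$ is almost fixed by $s_i$ or by some $t_{ij}$.
Any two points of $U_i$ are joined inside $U_i$ by three geodesic segments.
So, by (b), a geodesic with endpoints in $U_i$ stays within $O(1)$ of $U_i$.
Finally, $p_{ij}\in U_i\cap U_j$.

We now find a point close to all the sets $U_i$.
This is the coarse Helly property (compare \cite{CDV}).
Fix $o\in X$ and write $|y|=d_X(o,y)$.
Let $x_i$ be a point of the compact set $U_i$ nearest to $o$.
After relabelling, we may assume that $x=x_1$ is the farthest of these points from $o$.
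Let $j\ne1$ and $y=p_{1j}\in U_1\cap U_j$.
The geodesics $[x,y]$ and $[x_j,y]$ stay near $U_1$ and $U_j$ respectively, so (b) gives
\[(x|y)_o\geqslant|x|-O(1),\qquad(x_j|y)_o\geqslant|x_j|-O(1).\]
Since $|x_j|\leqslant|x|$, hyperbolicity gives $(x|x_j)_o\geqslant|x_j|-O(1)$.
Using also $(x_j|y)_o\leqslant|x_j|$, we obtain
\[(x_j|y)_x=(x_j|y)_o+|x|-(x|x_j)_o-(x|y)_o=O(1).\]
By (b), $x$ is within $O(1)$ of $[x_j,y]$, and hence of $U_j$.

So for every $i$, the point $x$ is almost fixed by $s_i$ or by some $t_{ij}$.
A generator $s_i$ accounts for one index and a generator $t_{ij}$ for at most two.
Hence at least $k/3$ generators of one of the two types almost fix $x$.
Distinct generators of the same type do not commute.
\end{proof}

\section{Proofs of the main results and further remarks}\label{sec: proofs}

\begin{proof}[Proof of the Main Theorem]
Part \eqref{main: box} is contained in Proposition \ref{prop: box}.

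Let $p>\delta(G,d)$.
By Proposition \ref{prop: variational}, for large $n$ the Cayley graph of $(G,S_n)$ has a visual metric $\theta$ of some dimension $0<p'<p$.
Then $\theta^{p'/p}$ is a visual metric of dimension $p$.
This proves \eqref{main: Cayley}.

Let $V$ be the infimum of the dimensions of visual metrics of Cayley graphs, and let $D$ be the infimum of $\delta(G,d)$ over compatible metrics.
Theorem \ref{thm: classical} and \eqref{main: Cayley} give
\[\Confdim Z\leqslant\Visdim G\leqslant V\leqslant D.\]
An Ahlfors regular metric has equal box and Hausdorff dimensions, so \eqref{main: box} gives $D\leqslant\Confdim Z$.
This proves \eqref{main: Kleiner}.

Part \eqref{main: Hausdorff} follows from Proposition \ref{prop: weighted}.
\end{proof}

\begin{remark}
If $d$ is an Ahlfors $Q$-regular metric in the gauge, Propositions \ref{prop: box} and \ref{prop: variational} give
\[p_n\leqslant\frac{Qn+O(1)}{n-b}=Q+O(1/n).\]
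This is the rate stated in the introduction.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor: walk}]
By the Main Theorem, there is a compatible metric $d$ with $\delta(G,d)<p$.
Take $n$ so large that Proposition \ref{prop: variational} applies and $p_n<p$.
Let $\mu$ be the uniform measure on $S_n$.
The walk reaches a given $s\in S_n$ in one step with probability $1/\#S_n$.
Hence
\[\frac1p\,\ell_\mu(s)\leqslant\frac{\log\#S_n}{p}\leqslant n-b.\]
By Theorem \ref{thm: Green}, the function $\ell_\mu/p$ belongs to $\cL(G)$.
Part (1) of Proposition \ref{prop: variational} then gives a visual metric $\theta$ of $\ell_\mu$ with parameter $1/p$.
It belongs to the conformal gauge.
By Theorem \ref{thm: Green}, the harmonic measure is Ahlfors $p$-regular for $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: Mobius gap}]
The conformal dimension is given by Corollary \ref{cor: confdim one}.
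Let $d$ be a M\"obius metric on $\partial W_k$, and put $C=C_0\log4$.
Apply Lemma \ref{lem: Helly} to the space of Lemma \ref{lem: hull}.
We obtain generators $u_1,\dots,u_N$, with $N\geqslant k/3\geqslant3$, and a constant $c_1>0$ such that
\begin{equation}\label{eqn: words}
d(w\xi,w\eta)\geqslant c_1e^{-Cj}\,d(\xi,\eta)
\end{equation}
for every word $w$ of length $j$ in $u_1,\dots,u_N$.

These generators span an isometrically embedded free product of $N$ groups of order two.
Its boundary, the space of infinite reduced words, embeds continuously in $\partial W_k$.
Define
\[\pi:\{2,\dots,N\}^{\mathbb N}\to\partial W_k,\qquad\pi(a_1,a_2,\dots)=u_{a_1}u_1u_{a_2}u_1\cdots.\]
By compactness, sequences with different first terms have images a definite distance apart.
So if $a$ and $a'$ first differ in position $j+1$, then \eqref{eqn: words} gives
\[d(\pi(a),\pi(a'))\geqslant c_2e^{-2Cj}\]
for a constant $c_2>0$.
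Let $\sigma$ be the image under $\pi$ of the uniform Bernoulli measure.
A set of diameter less than $c_2e^{-2Cj}$ has $\sigma$-measure at most $(N-1)^{-j}$.
The mass distribution principle yields
\[\dimH(\partial W_k,d)\geqslant\frac{\log(N-1)}{2C}\geqslant\frac{\log(k/3-1)}{2C}.\]
For $k\geqslant9$, this is at least an absolute positive multiple of $\log k$, which proves (1).

For a geometric action on a $\mathrm{CAT}(-1)$ space $X$, the function $e^{-(\cdot|\cdot)_o}$ is a M\"obius metric \cite{Bou95}.
Its dimension is $h(X)$, by Theorem \ref{thm: classical}.
So (2) follows from (1).
\end{proof}

\begin{remark}\label{rem: classical range}
The same groups show why Proposition \ref{prop: criterion} is needed.
Suppose that $W_k$ acts geometrically on a $\Delta$-hyperbolic space $X$, where $\Delta>0$.
Counting reduced words in the generators of Lemma \ref{lem: Helly} gives
\[h(X)\geqslant\frac{\log(k/3-1)}{C_0\Delta}.\]
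The classical construction of visual metrics requires $\alpha\Delta$ to be at most an absolute constant.
The metrics it produces therefore have dimension $h(X)/\alpha$ at least an absolute positive multiple of $\log k$, whichever action is used.
By the Main Theorem, $W_k$ nevertheless has Cayley graphs with visual metrics of dimension arbitrarily close to $1$.
\end{remark}

\end{document}
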